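\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\e{\varepsilon}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\title{Zeros of higher order Poincar\'e-Pontryagin functions:\\ an explicit bound independent of the order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\noindent 2020 MSC numbers: 34C07, 34C08
\begin{abstract}
Let $f$ be a Morse polynomial of degree $n+1$, transversal to infinity, whose critical values may coincide. Under a topological non-resonance condition we bound explicitly, to all orders, the number of limit cycles born from a period annulus of $df=0$ in perturbations of degree $n$. We also show that the perturbations preserving the annulus are Darboux integrable. If $f$ has at most one multiple critical value, the condition always holds and the bound is polynomial in $n$.
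\end{abstract}

\section{Statement of the result}
Let $f\in\R[x,y]$ have degree $n+1\geq3$, and let $\gamma(t)\subset f^{-1}(t)$ be a continuous family of periodic orbits of $df=0$, where $t$ runs over an open interval $\sigma$. We wish to count the limit cycles of
\begin{equation}\label{eq}
\omega=df-\e\omega_1-\e^2\omega_2-\dots=0
\end{equation}
which are born from the annulus ${\cal A}=\cup_t\gamma(t)$. Here the series converges, and the $\omega_i$ are real one-forms with polynomial coefficients of degree at most $n$. Unless it is the identity, the return map has the form
\begin{equation}\label{return}
{\cal P}(t,\e)=t+\e^kM_k(t)+O(\e^{k+1}),\qquad M_k\not\equiv0,
\end{equation}
and the limit cycles are controlled by the zeros of $M_k$. Gavrilov \cite{g05} proved that $M_k$ is a combination of iterated integrals of length at most $k$ and satisfies a Fuchs equation. The order $k$ can be arbitrarily large, however. To bound the cyclicity of ${\cal A}$ one needs an estimate of the number of zeros in which $k$ does not appear.

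Throughout the paper $f$ is \emph{transversal to infinity} (its top homogeneous part is square free) and \emph{Morse} (its complex critical points are non-degenerate). The critical values need not be distinct. The letter $C$ stands for absolute constants.

Put $S_t=f^{-1}(t)\subset\C^2$ and let $\bar S_t$ be its projective closure. For a regular value $t_0\in\sigma$ let $F=\pi_1(S_{t_0})$, with lower central series $F_1=F$, $F_{j+1}=(F,F_j)$. Following \cite{gi}, let $G\subset F$ be the normal subgroup generated by the orbit of the free homotopy class of $\gamma(t_0)$ under the monodromy of $f$. Let $V\subset H^1(S_{t_0},\C)$ be the space of classes vanishing on $G$. For two classes $a,b$ and $j\geq1$ there is a homomorphism $\langle a,b\rangle_j:F_{j+1}/F_{j+2}\to\C$ whose value on $(x_1,(x_2,\dots(x_j,x_{j+1})\dots))$ is
\begin{equation}\label{pairing}
a(x_1)\cdots a(x_{j-1})\,\bigl(a(x_j)b(x_{j+1})-b(x_j)a(x_{j+1})\bigr).
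\end{equation}
Up to sign it is the iterated integral $\int a\cdots a\,b$ of length $j+1$.

\begin{definition}
The family $\gamma$ is non-resonant if there is an integer $c\geq1$ with the following property. For all linearly independent $a,b\in V$ there exist $j\leq c$ and $g\in G\cap F_{j+1}$ with $\langle a,b\rangle_j(g)\neq0$. The least such $c$ is the index of $\gamma$.
\end{definition}

The condition involves only the topology of $f$ and $\gamma$. Our main result reads as follows.

\begin{theorem}\label{main}
Let $\gamma$ be non-resonant of index $c$.
\begin{itemize}
\item[(i)] Whatever the perturbation and the order $k$, the function $M_k$ has at most $Cn^{10c+19}$ zeros on $\sigma$, counted with multiplicity. The same number bounds the cyclicity of the open annulus ${\cal A}$ in the space of all real vector fields of degree at most $n$.
\item[(ii)] If ${\cal P}(t,\e)\equiv t$, then for every small $\e$ there is a polynomial $H\neq0$ of degree at most $n+1$ such that $\omega/H$ is closed.
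\end{itemize}
\end{theorem}

By the cyclicity of ${\cal A}$ we mean the supremum of the cyclicities of its compact subannuli. The hypothesis is verified in Appendix B in the following cases.

\begin{theorem}\label{examples}
If the monodromy orbit of $\gamma$ spans $H_1(\bar S_{t_0},\Q)$ and $f$ has at most two reducible fibers, then $\gamma$ is non-resonant of index one. This holds for every family of ovals of $f$, provided that at most one fiber of $f$ contains more than one critical point.
\end{theorem}

The exceptional fiber may be any nodal curve. For instance, every period annulus of a generic product of $n+1$ real lines has cyclicity at most $Cn^{29}$. Already for three lines $M_k$ need not be an Abelian integral \cite{gi}.

When all critical values are distinct, Ilyashenko's theorem \cite{ily} reduces the problem to Abelian integrals. Their zeros were bounded explicitly by Binyamini, Novikov and Yakovenko \cite{bny}, and polynomially by Dong, Liu and Sun \cite{dls}. For higher orders Benditkis and Novikov \cite{bn} gave an explicit bound which grows with $k$. The length of the iterated integrals in $M_k$ was bounded in topological terms in \cite{mnop}, but this leaves the degrees of their entries uncontrolled. The quadratic triangle was settled by Iliev \cite{ili}. Products of lines were studied by Movasati \cite{mov}, whose work on logarithmic centers is the closest predecessor of (ii), and by Uribe \cite{uri}. The finiteness theorem of \cite{gn} and the uniform finiteness of the number of limit cycles announced in \cite{oai} give no explicit estimate.

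We do not solve the problem for all annuli. Suppose that $f$ is even in $y$ and $\gamma$ is symmetric. Then $G$ dies in the fundamental group of the quotient of $S_{t_0}$ by the reflection, and two independent classes pulled back from this quotient violate the definition. Such annuli are not covered, and neither are degenerate critical points or perturbations of degree greater than $n$.

The key step is in section \ref{sapprox}. We show that if $k$ is large, then (\ref{eq}) has an approximate polynomial integrating factor $1/H$, and we take $H$ as a new Hamiltonian. With respect to $H$, the first $c+1$ terms of the perturbation series already determine $M_k$. In section \ref{sproof} we count the zeros of these terms, by extending to iterated integrals the Hodge metric method of \cite{dls}.

\section{The approximation of $M_k(t)$}\label{sapprox}
If $d\omega\equiv0$, then ${\cal P}(t,\e)\equiv t$ and Theorem \ref{main}(ii) holds with $H=1$. We assume therefore that $d\omega$ vanishes to a finite order $v\geq1$ at $\e=0$. This section is devoted to the following statement.

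\begin{theorem}\label{approx}
Let $\gamma$ be non-resonant of index $c$ and let (\ref{return}) hold. One can write $\omega=dH-\e^v\eta$, where $H$ and $\eta$ are real, analytic in $\e$, of degrees at most $n+1$ and $n$, and $H|_{\e=0}=f$, so that the following is true. Let
$$
t+\sum_{j\geq1}s^jN_j(t,\e)
$$
be the return map along $\gamma$ of the foliation $dH-s\eta=0$, on any analytic transversal parameterized by $t=H$. Then
\begin{equation}\label{trunc}
\sum_{j=1}^{c+1}\e^{jv}N_j(t,\e)=\e^kM_k(t)+O(\e^{k+1}).
\end{equation}
\end{theorem}

We write $[\alpha]$ for the class of a one-form in $H^1(S_t,\C)$, and $\Theta/df$ for the Gelfand-Leray form of a two-form. Thus $\frac{d}{dt}[\alpha]=[d\alpha/df]$. A hat denotes the homogeneous part of the highest allowed degree. We use three standard facts.

\begin{description}
\item[(a)] Let $\deg\alpha\leq n$ and $\deg\Theta\leq2n$. The substitution $(x,y)\to t^{1/(n+1)}(x,y)$ shows that $t^{-1}[\alpha]$ and $t^{-1}[\Theta/df]$ are convergent power series in $t^{-1/(n+1)}$ near infinity. The constant term of the second is the class of $\hat\Theta/d\hat f$ on $\{\hat f=1\}$. The periods of $\alpha$ and $\Theta/df$ along a small loop around a point at infinity of $S_t$ are entire functions of $t$.
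\item[(b)] The monodromy at infinity is induced by the automorphism $(x,y)\to e^{2\pi i/(n+1)}(x,y)$ of $\{\hat f=1\}$, whose quotient is rational. It therefore has finite order and fixes no non-zero class of $H^1(\bar S_t,\C)$. The monodromy around each critical value is unipotent.
\item[(c)] Let $h_g$ be the holonomy map of (\ref{eq}) along $g\in F$. If ${\cal P}(t,\e)=t+O(\e^K)$, then $h_g={\rm id}+O(\e^K)$ for all $g\in G$. Indeed, this property survives analytic continuation, conjugation and composition \cite{gi}.
\end{description}

\begin{lemma}\label{exact}
Let $\Theta\neq0$ be a polynomial two-form with $[\Theta/df]\equiv0$. Then $\Theta=df\wedge dR$ for a polynomial $R$ with $1\leq\deg R=\deg\Theta-n+1$.
\end{lemma}
{\bf Proof.} The fibers of $f$ are reduced. They are connected, since two components of a fiber cannot meet at infinity. Choose a non-zero polynomial $m$ with $m(f)\in(f_x,f_y)$. Then $m(f)\Theta=df\wedge\alpha$, where $\alpha$ is polynomial and $[\alpha]\equiv0$. For a polynomial with isolated critical points and connected fibers, such a form is $dA+Bdf$ with polynomial $A,B$ \cite{g98}. Hence $m(f)\Theta=df\wedge dA$.

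If $m(\tau)=0$, then $A$ is constant on $S_\tau$. After subtracting this constant we may cancel the factor $f-\tau$. Repeating this we get $\Theta=df\wedge dR$. Choose $R$ of least degree. Its top part is not a multiple of a power of $\hat f$. As $\hat f$ is square free, the two top parts have non-zero Jacobian, which gives the degree of $R$. $\Box$

\medskip
For a polynomial $H$ put
$$
\Theta(H)=H\,d\omega-dH\wedge\omega=H^2\,d(\omega/H).
$$
This expression is linear in $H$.

\begin{proposition}\label{factor}
Let $\gamma$ be non-resonant of index $c$ and let ${\cal P}(t,\e)=t+O(\e^K)$. There exist an integer $w\geq v$ and a real polynomial $H(x,y,\e)$, of degree at most $n+1$ in $x,y$, such that
\begin{equation}\label{cong}
\omega-dH=O(\e^v),\qquad \Theta(H)=O(\e^w),\qquad K\leq w+cv .
\end{equation}
\end{proposition}
{\bf Proof.} It is enough to find a complex $H$, as its real part will do as well. The terms of $\omega$ of order less than $v$ are closed. Integrating them we get $\omega=dH-\e^v\eta$ with $H|_{\e=0}=f$. The first two conditions then hold with $w=v$, so we may assume $K>v$.

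Put $\eta_0=\eta|_{\e=0}$ and $\kappa(t)=[\eta_0]$. In the coordinate $t=H$ we have
$$
h_x(t)=t+\e^v\kappa(t)(x)+O(\e^{v+1}),\qquad x\in F .
$$
By (c), $\kappa(t)\in V$. As $d\eta_0\neq0$ has degree at most $n-1$, Lemma \ref{exact} gives $\kappa'\not\equiv0$.

We shall compute commutators by the following rule. If $h_i(u)=u+\varphi_i(u)$ with $\varphi_i=O(\e)$, then up to sign the leading term in $\e$ of $(h_1,h_2)-{\rm id}$ is that of
\begin{equation}\label{comm}
\bigl(\varphi_2(u+\varphi_1)-\varphi_2(u)\bigr)-\bigl(\varphi_1(u+\varphi_2)-\varphi_1(u)\bigr).
\end{equation}

\emph{First case: the values of $\kappa$ do not lie on one line through the origin.} By (a) we can write near infinity
$$
\kappa(t)=(t^\lambda+\dots)\,a+(t^\mu b+\dots),\qquad \mu<\lambda\leq1,
$$
where $a,b\in V$ are independent and the dots are lower powers of $t$. By (\ref{comm}), for $g\in F_{j+1}$ we have
$$
h_g=t\pm\e^{(j+1)v}\kappa_g(t)+O(\e^{(j+1)v+1}).
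$$
Here $\kappa_g$ is additive in $g$ and vanishes on $F_{j+2}$. For an iterated commutator $g$, the field $\kappa_g\partial_t$ is the corresponding iterated bracket of the fields $\kappa(t)(x_i)\partial_t$. Since $[t^\lambda\partial_t,t^\nu\partial_t]=(\nu-\lambda)t^{\nu+\lambda-1}\partial_t$, comparison with (\ref{pairing}) gives
$$
\kappa_g(t)=\langle a,b\rangle_j(g)\prod_{i=0}^{j-1}\bigl(\mu-\lambda+i(\lambda-1)\bigr)\;t^{\mu+j(\lambda-1)}+\dots
$$
All factors of the product are negative. Hence $\kappa_g\not\equiv0$ for some $j\leq c$ and some $g\in G\cap F_{j+1}$. By (c), $K\leq(c+1)v$, which is (\ref{cong}) with $w=v$.

\emph{Second case: $\kappa(t)=\xi(t)a$ with $a\in V$.} The line $\C a$ is invariant under the monodromy group, which is generated by unipotent maps. Thus $a$ is invariant. By (b), $a(x_\infty)\neq0$ for a small loop $x_\infty$ around some point at infinity. By (a), $\xi$ is a polynomial of degree at most one, and it is not constant. After adding a complex constant to $f$ and $H$ and rescaling $a$, we have $\kappa(t)=ta$.

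We now improve $H$ step by step. Suppose that $H|_{\e=0}=f$, $\omega-dH=O(\e^v)$ and
$$
\Theta(H)=\e^w\Theta_0+O(\e^{w+1}),\qquad w\geq v,\quad\deg\Theta_0\leq2n .
$$
We claim that
\begin{equation}\label{small}
[\Theta_0/df]=o(t)\qquad(t\to\infty).
\end{equation}
Let $E$ be the Euler field. The form $\hat\omega/\hat H$ is homogeneous of weight zero, so $i_E\,d(\hat\omega/\hat H)=-d(i_E\hat\omega/\hat H)$. Taking the coefficient of $\e^w$ we see that $i_E\hat\Theta_0$ is exact on $\{\hat f=1\}$. On this curve it equals $(n+1)\hat\Theta_0/d\hat f$, and (\ref{small}) follows from (a).

Suppose first that $[\Theta_0/df]=\phi(t)a$. Evaluation on $x_\infty$ shows that $\phi$ is entire, so it is a constant by (\ref{small}). As $[d\eta_0/df]=a$, Lemma \ref{exact} gives $\Theta_0-\phi\,d\eta_0=df\wedge dR$ with $\deg R\leq n+1$. Since $d\omega=-\e^vd\eta_0+O(\e^{v+1})$, we obtain
$$
\Theta(H+\phi\,\e^{w-v}-\e^wR)=O(\e^{w+1}).
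$$
At the first step $w=v$ and $[\Theta_0/df]=\kappa-t\kappa'=0$. So this step can be made, with $\phi=0$, and no step changes $H|_{\e=0}$. We repeat the construction as long as possible. If we reach $w\geq K$, we are done. Otherwise we stop at some $w$ with $v<w<K$, for which $[\Theta_0/df]$ is not a multiple of $a$.

In the latter case write $\omega/H=\theta+\e^w\alpha+O(\e^{w+1})$ near a regular fiber $S_t$, $t\neq0$, where $\theta$ is the Taylor polynomial in $\e$ of degree $w-1$. Then $\theta$ is closed and $d\alpha=\Theta_0/f^2$. Take a primitive $u=\log t+O(\e)$ of $\theta$ as the coordinate on the transversal. Integrating $\omega/H=0$ along the leaves we find
\begin{equation}\label{hol}
h_x(u)=u+A_x(\e)+\e^wB(u)(x)+O(\e^{w+1}),
\end{equation}
where
$$
A_x=-\int_x\theta=\e^va(x)+O(\e^{v+1}),\qquad \frac{dB}{du}=-t^{-1}[\Theta_0/df].
$$
As $K>w$ and $A_x$ does not depend on $u$, (c) shows that $dB/du$ takes values in $V$. By (a) and (\ref{small}),
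$$
\frac{dB}{du}\equiv t^\nu b+\dots\pmod a,\qquad \nu<0,
$$
where $b\in V$ is independent of $a$.

We apply (\ref{comm}) to the maps (\ref{hol}), remembering that $w>v$. The leading term of $h_{(x,y)}-{\rm id}$ is
$$
\pm\e^{w+v}\bigl(a(x)B'(u)(y)-a(y)B'(u)(x)\bigr).
$$
Each further commutator with some $h_z$ applies $\pm\e^va(z)\,d/du$ to it. Therefore, for $g\in F_{j+1}$,
$$
h_g(u)=u\pm\e^{w+jv}\bigl(\nu^{j-1}\langle a,b\rangle_j(g)\,t^\nu+\dots\bigr)+O(\e^{w+jv+1}).
$$
The expression in parentheses is non-zero for some $j\leq c$ and some $g\in G\cap F_{j+1}$. By (c), $K\leq w+cv$. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{approx}.} Apply Proposition \ref{factor} with $K=k$, and define $\eta$ by $\omega=dH-\e^v\eta$. Clearly $k\geq v$. Replacing $w$ by $\min(w,k)$ we may assume that $v\leq w\leq k\leq w+cv$. Adding a constant to $H$ only translates $t$, so we may work with $H$ as given by the Proposition. By analyticity it suffices to prove (\ref{trunc}) near an oval on which $H|_{\e=0}\neq0$.

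We have $d(\eta/H)=O(\e^{w-v})$. Hence $\eta/H=\beta+O(\e^{w-v})$, where the Taylor polynomial $\beta$ is closed. The foliation $dH/H-s\beta=0$ is given by a closed form. In a coordinate depending analytically on $t,s,\e$, its return map is the translation by $s\int_\gamma\beta$. This map differs from the return map of $dH-s\eta=0$ by a multiple of $s\e^{w-v}$.

For $s=\e^v$ the latter map is conjugate to (\ref{return}), so it is the identity modulo $\e^w$. It follows that $\int_\gamma\beta=O(\e^{w-v})$. Consequently the whole series $\sum s^jN_j(t,\e)$ is divisible by $\e^{w-v}$. For $s=\e^v$ its terms with $j\geq c+2$ contribute $O(\e^{w+(c+1)v})$, and $w+(c+1)v>k$. This proves (\ref{trunc}). $\Box$

\section{Proof of Theorem \ref{main}}\label{sproof}
Part (ii) follows from Proposition \ref{factor}, in which $K$ is now arbitrary. The linear map $H\mapsto\Theta(H)$ on polynomials of degree at most $n+1$ annihilates, to any given order in $\e$, a vector which is non-zero at $\e=0$. Its maximal minors thus vanish identically, and it has a kernel for every small $\e$.

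For part (i) we first describe the analytic continuations of the left side of (\ref{trunc}). We then bound the variation of their argument, and finally count the zeros. Put
$$
\ell=c+1\geq2,\qquad r=2n^{2\ell+1}.
$$

\subsection{The monodromy of the truncated return map}
Fix a small real $\e$. Then $H$ is Morse and transversal to infinity. In this subsection and the next, $S_t$ denotes the fiber of $H$. As transversal we take a real line $L$ which avoids the critical points of $H$ and on which $H$ has degree $n+1$. Let $\Delta$ consist of $0$, $1$ and the critical values of $H$ and of $H|_L$. Put $X=\C\setminus\Delta$, and note that $|\Delta|\leq n^2+n+2$.

Let ${\bf H}$ be the local system $H_1(\bar S_t,\C)$ on $X$, let ${\bf E}$ be the permutation local system of the points of $L\cap S_t$, and put
$$
{\bf W}={\bf E}\otimes\bigoplus_{j=0}^{\ell}{\bf H}^{\otimes j}.
$$
The local system ${\bf W}$ is self-dual. It is semisimple by Deligne's theorem \cite{del}.

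\begin{lemma}\label{space}
Every linear combination of $N_1,\dots,N_\ell$ with constant coefficients belongs to a monodromy invariant space ${\cal V}$ of multivalued holomorphic functions on $X$ such that
\begin{itemize}
\item[(i)] $\dim{\cal V}\leq r$, and every composition factor of ${\cal V}$ occurs in ${\bf W}$;
\item[(ii)] in sectors, the elements of ${\cal V}$ are $O(|t-\tau|^{-2\ell})$ near $\tau\in\Delta$ and $O(|t|)$ near infinity.
\end{itemize}
\end{lemma}
{\bf Proof.} Let $p\in L\cap S_t$. The holonomy of $dH-s\eta=0$ makes $\pi_1(S_t,p)$ act on germs of functions of $t$ and $s$ modulo $s^{\ell+1}$. This action is trivial modulo $s$. If $I_p$ is the augmentation ideal of the complex group algebra, then $I_p^{\ell+1}$ acts by zero. Apply an element of $I_p$ to the function $t$ and take the given combination of the coefficients of $s,\dots,s^\ell$. This defines a linear map on $\bigoplus_pI_p/I_p^{\ell+1}$, compatible with analytic continuation. Let ${\cal V}$ be its image.

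The source has a filtration with quotients ${\bf E}\otimes H_1(S_t,\C)^{\otimes j}$, $1\leq j\leq\ell$. The local system $H_1(S_t,\C)$ has rank $n^2$ and is an extension of ${\bf H}$ by a trivial system. This proves (i).

Let $t\to\tau$ in a sector and put $\delta=|t-\tau|/2$. A given loop can be represented by a bounded family $g(t',\vartheta)\in S_{t'}$, $0\leq\vartheta\leq1$, which is holomorphic in $|t'-t|<\delta$ and satisfies $\partial_\vartheta g=O(|\log\delta|)$. To see this, use segments in local trivializations of $H$ away from the critical points, and segments in the coordinate $\log z_1$ in the Morse charts $H-\tau=z_1z_2$. The foliation pulls back to
$$
dt'=s(A\,d\vartheta+B\,dt'),\qquad A=O(|\log\delta|),\quad B=O(1/\delta)\quad\mbox{for }|t'-t|<\delta/2 .
$$
If $\delta$ is small and $|s|\leq\delta^2$, the solution starting at $t$ stays in this disc. The Cauchy inequalities give $N_j=O(\delta^{-2j})$. At infinity the substitution in (a) gives $N_j=O(|t|)$. $\Box$

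\subsection{The variation of the argument}
For an arc $\Gamma$ put ${\rm Var}_\Gamma\,\phi=\int_\Gamma|d\arg\phi|$. If $D$ is a disc, $\lambda D$ is the concentric disc with radius multiplied by $\lambda$. The next Proposition rests on the idea of \cite{dls} to measure the Wronskians in the Hodge norm. As ${\cal V}$ need not be semisimple, we use only Wronskians adapted to a composition series.

\begin{proposition}\label{var}
Let $2D\subset X$ and let $\Gamma\subset\frac12D$ be an arc of a circle. Then ${\rm Var}_\Gamma\,\phi\leq Cr^4$ for every non-zero $\phi\in{\cal V}$.
\end{proposition}
{\bf Proof.} Let $\rho\,|dt|$ be the hyperbolic metric of $X$. Its area is at most $2\pi|\Delta|\leq Cr$. Uniformize $X$ by the unit disc centered at any chosen point. The period map of $\bar S_t$ becomes a holomorphic symmetric matrix $Z$ of operator norm less than one, with $Z(0)=0$. In a suitable flat frame the Hodge metric of ${\bf H}$ has Gram matrix
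$$
(1+Y)(1-Y)^{-1},\qquad Y=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}.
$$
By the Cauchy inequalities its first two derivatives at the center are bounded by absolute constants. Give ${\bf E}$ its flat metric. Passing to tensor products, we get two properties of ${\bf W}^{\otimes m}$, $m\leq r$. Parallel transport along a path of hyperbolic length $\lambda$ changes norms by a factor at most $e^{Cr^2\lambda}$. Moreover, every holomorphic section $\Phi\not\equiv0$ satisfies
\begin{equation}\label{curv}
\nabla^2\log\|\Phi\|\geq-Cr^2\rho^2 .
\end{equation}

Fix a composition series $0={\cal V}_0\subset{\cal V}_1\subset\dots$ of ${\cal V}$ and put $r_i=\dim{\cal V}_i$. Embed the dual of each factor into ${\bf W}$ and give it the induced metric. Let $r_i<m\leq r_{i+1}$. Consider the Wronskian of a basis of ${\cal V}_i$ followed by $m-r_i$ elements of ${\cal V}_{i+1}$. It depends only on the classes of these elements modulo ${\cal V}_i$. These Wronskians therefore form a single-valued holomorphic section $\Phi_m\not\equiv0$ of
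$$
\Bigl(\det{\cal V}_i\otimes\textstyle\bigwedge^{m-r_i}({\cal V}_{i+1}/{\cal V}_i)\Bigr)^*\subset{\bf W}^{\otimes m}.
$$

Put $U=\log\|\Phi_m\|$. The norms of flat sections grow at the punctures at most like powers of the logarithm. By Lemma \ref{space}(ii), $U\leq3r^2\log(1/|t-\tau|)$ near $\tau\in\Delta$ and $U\leq3r^2\log|t|$ near infinity. Let
$$
U_1(t)=3r^2\sum_{\tau\in\Delta}\log|t-\tau|+Cr^2\int_X\log\frac{|t-z|}{1+|z|}\,\rho(z)^2\,d{\rm Area}(z).
$$
By (\ref{curv}), both $U_1$ and $U+U_1$ are subharmonic on the whole of $\C$. Both are at most $Cr^3\log|t|$ near infinity. So $U$ is, up to an additive constant, the logarithmic potential of a signed measure of total variation at most $Cr^3$. The mean oscillation of $\log|t-z|$ on discs is bounded by an absolute constant. Hence the mean of $|U-U_D|$ over $D$ is at most $Cr^3$, for some number $U_D$.

Choose a basis $(\phi_j)$ of ${\cal V}$ adapted to the series and orthonormal in each factor at the center of $D$. Let $\mu_m(t)$ be the largest modulus of a coordinate of $\Phi_m(t)$ in this basis. On $D$ the function $\log\mu_m$ is subharmonic and differs from $U$ by at most $Cr^2$. The mean value inequality gives
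$$
\max_{\frac34\bar D}\mu_m\leq e^{Cr^3}\mu_m(t_m)\qquad\mbox{for some }t_m\in\tfrac14\bar D .
$$

Put $\psi_i=\sum_jA_{ij}\phi_j$, where $A$ is block diagonal with respect to the series and the entries of the blocks have modulus one. Let $W_m$ be the Wronskian of $\psi_1,\dots,\psi_m$. It is a polynomial of degree at most one in each $A_{ij}$, with at most $r^r$ terms, whose coefficients are up to sign the coordinates of $\Phi_m$. Thus $|W_m|\leq r^r\mu_m$. By Jensen's formula in each variable, the mean of $\log|W_m(t_m)|$ over all $A$ is at least $\log\mu_m(t_m)$. We can therefore choose $A$ with $\prod_m|W_m(t_m)|/\mu_m(t_m)\geq1$. Each factor is then at least $r^{-r^2}$, and for all $m$
$$
\max_{\frac34\bar D}|W_m|\leq e^{Cr^3}\max_{\frac14\bar D}|W_m| .
$$
By Lemma \ref{voor}(i) of Appendix A, ${\rm Var}_\Gamma W_m\leq Cr^3$.

Finally let $W_m^\phi$ be the Wronskian of $\psi_1,\dots,\psi_m,\phi$, with $W_0=1$ and $W_0^\phi=\phi$. The classical identity
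$$
\bigl(W_{m-1}^\phi/W_m\bigr)'=W_{m-1}W_m^\phi/W_m^2
$$
and Lemma \ref{voor}(ii) give ${\rm Var}_\Gamma W_{m-1}^\phi\leq{\rm Var}_\Gamma W_m^\phi+Cr^3$, as long as $W_m^\phi\not\equiv0$. For the first $m\leq r$ with $W_m^\phi\equiv0$, the function $W_{m-1}^\phi$ is a constant multiple of $W_m$. Summation proves the Proposition for arcs avoiding the zeros of these functions. The general case follows by Fatou's lemma. $\Box$

\medskip
If the annulus $R/2\leq|t-z|\leq2R$ lies in $X$, the circle $|t-z|=R$ is covered by a bounded number of discs $\frac12D$ as above. The variation of the argument along it is then also at most $Cr^4$.

\begin{proposition}\label{annulus}
Let $\Lambda=e^{C_0r}$, where $C_0$ is a large absolute constant. Suppose that $z\in\R$, $R_1<R_2$, and that the annulus $R_1/\Lambda\leq|t-z|\leq\Lambda R_2$ lies in $X$. Let $\phi\in{\cal V}$ be non-zero and real on $z+(R_1,R_2)$. Then $\phi$ has at most $Cr^5$ zeros in the domain $R_1<|t-z|<R_2$, $|\arg(t-z)|<\pi$. The same holds on the left of $z$.
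\end{proposition}
{\bf Proof.} The middle circle of the annulus has hyperbolic length at most $C/\log\Lambda$. The eigenvalues of its monodromy on $H_1(\bar S_t,\Z)$ thus have modulus at most $e^{C/\log\Lambda}$. By \cite{bm}, a non-zero algebraic integer of degree at most $d$, whose conjugates all have modulus at most $1+1/(30d^2\log6d)$, is a root of unity. Here $d\leq n^2$ and $r\geq n^5$, so the eigenvalues are roots of unity. By Lemma \ref{space}(i) the same is true on ${\cal V}$. It remains to apply Lemma \ref{petrov} of Appendix A. $\Box$

\subsection{The number of zeros of $M_k$}
Denote by $\phi_\e$ the left side of (\ref{trunc}) divided by $\e^k$. It tends to $M_k$ uniformly near every $t\in\sigma$ for which the chosen intersection point of $L$ and $\gamma(t)$ is transversal. The set $\Delta$ tends to the corresponding set $\Delta_0$ for $f$. By Hurwitz's theorem, a bound for the complex zeros of $\phi_\e$ in a fixed open set, valid for all small $\e\neq0$, bounds the zeros of $M_k$ on the part of $\sigma$ inside this set.

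Given any $t_1\in\sigma$, choose $L$ meeting $\gamma(t_1)$ transversally and apply the argument principle on a small fixed circle around $t_1$. We find that every zero of $M_k$ has multiplicity at most $Cr^4$.

Now fix a compact interval $J\subset\sigma$, and choose $L$ through a point surrounded by all $\gamma(t)$, $t\in J$. Over each interval of $J\setminus\Delta_0$ there is a continuous transversal intersection point. Let $\Sigma$ be the set of real parts of the points of $\Delta_0$. The zeros in $\Sigma$ contribute at most $Cn^2r^4$.

Assign every other zero $t\in J$ to a nearest point $z\in\Sigma$. Then ${\rm dist}(t,\Delta_0)\geq|t-z|$. Fix $z$, and consider first the zeros for which $|t-z|$ is within a factor $2\Lambda$ of one of the numbers $|\tau-z|$, $\tau\in\Delta_0$. They are covered by $Cn^2\log\Lambda$ discs $\frac14D$ with $2\bar D\cap\Delta_0=\emptyset$. By Proposition \ref{var} each disc contains at most $Cr^4$ zeros. The remaining zeros assigned to $z$ lie in at most $Cn^2$ intervals to which Proposition \ref{annulus} applies for all small $\e$. Summing over $z$, the number of zeros in $J$ is at most
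$$
Cn^4r^5\leq C'n^{10c+19}.
$$
This bound does not depend on $J$.

The passage to the cyclicity is as in \cite{g08}. Let $d(t,\lambda)$, $t\in J$, be the displacement function of the family of all fields of degree at most $n$, where $\lambda=0$ corresponds to $df$. Principalize the ideal of its Taylor coefficients at one point of $J$, by a proper real analytic modification of the parameter space. Near each point $\mu_0$ above $\lambda=0$ we get $d=m(\mu)\tilde d(t,\mu)$, where $m$ is a monomial and $\tilde d(\cdot,\mu_0)\not\equiv0$. By analytic continuation this holds along the whole of $J$. The function $\tilde d(\cdot,\mu_0)$ is proportional to the function $M_k$ of a generic analytic arc through $\mu_0$. Rouch\'e's theorem and the compactness of the fiber above $\lambda=0$ complete the proof of Theorem \ref{main}. $\Box$

\appendix
\section{Variation of the Argument}
We recall here the known estimates used in section \ref{sproof}.

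\begin{lemma}\label{voor}
Let $\Gamma\subset\frac12D$ be an arc of a circle.
\begin{itemize}
\item[(i)] If $g\not\equiv0$ is holomorphic in $D$ and $\max_{\frac34\bar D}|g|\leq e^b\max_{\frac14\bar D}|g|$, then ${\rm Var}_\Gamma\,g\leq Cb$.
\item[(ii)] If $g$ is holomorphic near $\Gamma$ and $gg'$ has no zeros on $\Gamma$, then ${\rm Var}_\Gamma\,g\leq{\rm Var}_\Gamma\,g'+4\pi$.
\end{itemize}
\end{lemma}
{\bf Proof.} By Jensen's inequality $g$ has at most $Cb$ zeros in $\frac23D$. Each of the corresponding Blaschke factors maps $\Gamma$ to a circular arc and contributes at most $2\pi$. After division by these factors, Harnack's inequality bounds the logarithmic derivative on $\frac12D$ by $Cb$ over the radius of $D$. This gives (i). Part (ii) is Voorhoeve's complex Rolle theorem, see \cite{ky}. $\Box$

\medskip
The next lemma is Petrov's argument in the form of \cite{ry,bny}.

\begin{lemma}\label{petrov}
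Let ${\cal V}$ be a space of dimension at most $r$ of multivalued holomorphic functions on $R_1\leq|t|\leq R_2$. Suppose that it is invariant under the monodromy $T$, and that the eigenvalues of $T$ have modulus one. Suppose also that the argument of every non-zero element varies by at most $B$ along each full turn of either boundary circle. Then a non-zero $\phi\in{\cal V}$ which is real on $(R_1,R_2)$ has at most $r(B+1)$ zeros in $R_1<|t|<R_2$, $|\arg t|<\pi$.
\end{lemma}
{\bf Proof.} For $|\mu|=1$ put
$$
\psi(t)=\bigl(\mu^{-1}\phi(te^{i\pi})-\mu\,\phi(te^{-i\pi})\bigr)/2i .
$$
On $(R_1,R_2)$ this is the imaginary part of $\mu^{-1}\phi(te^{i\pi})$. Let $N$ be its number of zeros there, with $N=0$ if $\psi\equiv0$. Along each side of the cut the argument of $\phi$ increases by at most $\pi(N+1)$. Zeros on the boundary are bypassed from inside, which only lowers the increment. Hence $\phi$ has at most $N+B+1$ zeros.

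We repeat the argument for $\psi$, and so on, letting $\mu^2$ run through the eigenvalues of $T$. Each step applies $T-\mu^2$, up to a constant factor and a half turn. After at most $r$ steps we obtain the zero function. $\Box$

\section{Which ovals are non-resonant?}
We know no complete answer. Here we prove Theorem \ref{examples}.

\medskip
\noindent{\bf The first assertion.} Since the orbit of $\gamma$ spans $H_1(\bar S_t,\Q)$, a class in $V$ is determined by its residues at infinity. So the monodromy acts trivially on $V$. An invariant class extends to the complement of the singular fibers, because the set of regular values has no second cohomology. Hence two classes $a,b\in V$ are represented by forms
$$
\theta_a=\sum\lambda_i\frac{df_i}{f_i},\qquad\theta_b=\sum\mu_i\frac{df_i}{f_i},
$$
where $f_i$ are the irreducible factors of $f-\tau_1$ and $f-\tau_2$. Here $\tau_1\neq\tau_2$ include all values with reducible fiber.

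Let $\Pi$ be the set of the $n+1$ points at infinity. The components of $S_{\tau_\nu}$, $\nu=1,2$, define a partition of $\Pi$. Let $V_\nu$ be the space of functions on $\Pi$ with zero sum which are constant on its parts. Put $a_\nu(p)=\lambda_i$, where $f_i=0$ is the component of $S_{\tau_\nu}$ through $p$, and define $b_\nu$ likewise. Subtracting multiples of $df/(f-\tau_\nu)$ we arrange that $a_\nu,b_\nu\in V_\nu$.

Components of different fibers meet only at infinity, with multiplicity $n+1$ at each common point. By B\'ezout's theorem, parts of sizes $d,d'$ of the two partitions have $dd'/(n+1)$ common points. In other words, the partitions are independent for the uniform measure on $\Pi$.

Suppose that $\langle a,b\rangle_1$ vanishes on $G\cap F_2$. We must show that $a$ and $b$ are dependent. For $g\in G$ the iterated integral $\Psi_t(g)=\int_{g(t)}\theta_a\theta_b$ is additive and independent of the base point, since $a$ and $b$ vanish on $G$. By assumption it depends only on the homology class of $g$. It extends to a linear form on the annihilator $V^\perp\subset H_1(S_t,\C)$, compatible with analytic continuation. As $\theta_b$ has a single-valued primitive along $g$,
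$$
\frac{d}{dt}\Psi_t(g)=\pm\int_{g(t)}\frac{\theta_a\wedge\theta_b}{df}.
$$
Let $\delta\in V^\perp$ be invariant under the monodromy around $\tau_\nu$. Then $\Psi_t(\delta)$ is single-valued near $\tau_\nu$, and so
\begin{equation}\label{res}
\mathop{\rm Res}_{t=\tau_\nu}\int_{\delta(t)}\frac{\theta_a\wedge\theta_b}{df}=0 .
\end{equation}
We use two kinds of cycles $\delta$.

Take three components $f_i,f_j,f_l$ of $S_{\tau_\nu}$. Let $\delta_{ij}$ vanish at a node $f_i=f_j=0$, oriented so that $f_i$ makes one positive turn along it. The cycle $\delta_{ij}+\delta_{jl}+\delta_{li}$ is annihilated by all the logarithmic forms above, so it lies in $V^\perp$. For this cycle (\ref{res}) reads
$$
(\lambda_i\mu_j-\lambda_j\mu_i)+(\lambda_j\mu_l-\lambda_l\mu_j)+(\lambda_l\mu_i-\lambda_i\mu_l)=0 .
$$
Thus the points $(\lambda_i,\mu_i)$ belonging to one fiber are collinear. Their weighted mean is zero, so $a_\nu\wedge b_\nu=0$. With fewer than three components this is automatic.

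Next let $\delta$ be the sum of the small loops around the points $p\in\Pi$ with coefficients $m_1(p)m_2(p)$, where $m_\nu\in V_\nu$. Let $z$ be a local equation of the line at infinity near $p$. In the coordinates $z,t$,
$$
\theta_a=(n+1)(a_1+a_2)(p)\frac{dz}{z}+a_1(p)\frac{dt}{t-\tau_1}+a_2(p)\frac{dt}{t-\tau_2}+d\bigl(O(z)\bigr).
$$
By the independence of the partitions $\delta\in V^\perp$. For the same reason (\ref{res}) at $\tau_1$ becomes
$$
(m_1,a_1)(m_2,b_2)=(m_1,b_1)(m_2,a_2),\qquad\mbox{where }(m,a)=\sum_{p\in\Pi}m(p)a(p).
$$
Hence $a_1\otimes b_2=b_1\otimes a_2$. Together with $a_\nu\wedge b_\nu=0$, this says that $(a_1,a_2)$ and $(b_1,b_2)$ are dependent in $V_1\oplus V_2$. So are $a$ and $b$.

\medskip
\noindent{\bf The second assertion.} Suppose that only $S_0$ may contain more than one critical point. A reducible fiber has at least $n\geq2$ nodes, so all other fibers are irreducible.

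An oval is not homologous to zero in $\bar S_t$. Otherwise it would separate $\bar S_t$ into two halves exchanged by conjugation, and would be the whole real locus. But a separating plane curve of degree $n+1$ has at least $(n+1)/2>1$ real components \cite{rok}. It remains to show that the monodromy acts irreducibly on $H_1(\bar S_t,\Q)$.

We begin with a product of lines, where the argument follows \cite{mov}. Take $n+1$ real tangents to a parabola, perturbed so that the non-zero critical values are distinct. This is possible because the logarithms of these values have distinct differentials with respect to the coefficients of one line. Each bounded region contains one center. The bounded regions are connected through their common sides, and for the standard system of paths the vanishing cycles of adjacent regions have intersection number $\pm1$.

By the Picard-Lefschetz formula, an invariant subspace either contains all these cycles or is orthogonal to all of them. In the second case the monodromy at infinity acts on it as the unipotent monodromy around $0$, so the subspace is zero by (b). In the first case the same reasoning applies to its orthogonal complement. This proves irreducibility for the product of lines.

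In general, fix the degrees and the geometric genera of the components of $S_0$. Consider the complex polynomials with these data which satisfy our assumptions. By the irreducibility of the Severi varieties \cite{har}, they form a non-empty Zariski open subset of an irreducible variety. The monodromy representation is constant on this connected set. Since the nodes of a plane curve can be smoothed independently, the set contains polynomials arbitrarily close to our product of lines. The monodromy group of such a polynomial contains that of the product, and so it is irreducible. $\Box$

\end{document}
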